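\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rk}{\mathrm{rk}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\En}{En}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Stab}{Stab}

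\title[The classification strength of $\alpha$-balanced groups]{The rank and classification strength of $\alpha$-balanced Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Allison and Panagiotopoulos found, for each countable ordinal $\alpha>0$, one $(\alpha+1)$-balanced Polish group with an action that no $\alpha$-balanced group classifies. We prove that no free probability measure preserving action of any Polish group is classifiable by a group of smaller weak balanced rank. In particular, for infinite $\alpha$, a non-archimedean Polish group is $\alpha$-balanced if and only if all of its actions are classifiable by $\alpha$-balanced groups. The corresponding statement for the weak rank holds at every level.

We then show that the latter statement fails for general Polish groups. To do so we construct an infinite-dimensional separable quasi-Banach space all of whose Borel actions are essentially countable. This answers in the negative a question of Kechris on locally compact groups, and it yields an atomic quasi-Banach space.
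\end{abstract}

\maketitle

\section{Introduction}

A {\bf Polish $G$-space} is a Polish space $X$ on which the Polish group $G$ acts continuously. We write $E^G_X$ for its orbit equivalence relation. An equivalence relation is {\bf classifiable by} a Polish group $H$ if it is Borel reducible to some $E^H_Y$. Certain properties of $G$ can be recovered from the complexity of the relations $E^G_X$. Solecki \cite{Sol} proved that $G$ is compact exactly when all of them are classifiable by compact groups. By Thompson \cite{Tho}, the same is true with ``compact'' replaced by {\bf CLI}, the property of having a compatible complete left-invariant metric.

Between these two classes lies the hierarchy of Allison and Panagiotopoulos \cite{AP}. As in their paper, $V\subseteq_1G$ means that $V$ is an open neighborhood of $1_G$.

\begin{definition}[{\cite[Definition 1.1 and Section 7]{AP}}]
For $V,U\subseteq_1G$, put $\rk(V,U)\le\beta$ if either $U\subseteq V$, or there is $W\subseteq_1G$ with $\rk(V,gWg^{-1})<\beta$ for all $g\in U$. Define $\rk^*(V,U)$ by the same recursion, with ``$U\subseteq FV$ for some finite $F\subseteq G$'' in place of ``$U\subseteq V$''. The value is $\infty$ if no ordinal bounds it. Let
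\[\rk(G):=\sup_{V\subseteq_1G}\big(\rk(V,G)+1\big),\qquad \rk^*(G):=\sup_{V\subseteq_1G}\big(\rk^*(V,G)+1\big).\]
The group $G$ is {\bf $\alpha$-balanced} if $\rk(G)\le\alpha$, and {\bf weakly $\alpha$-balanced} if $\rk^*(G)\le\alpha$.
\end{definition}

The two notions agree for infinite $\alpha$; see Lemma \ref{L:basic}. The weakly $1$-balanced Polish groups are the compact ones, and those of countable rank are the CLI groups \cite[Theorem 1.2]{AP}. The main dynamical result of \cite{AP}, which extends \cite{AP21}, is that the Bernoulli shift of one particular $(\alpha+1)$-balanced group, $\mathrm{Aut}(\Z[\alpha])$, is not classifiable by $\alpha$-balanced groups. Here we ask whether \emph{every} group of rank greater than $\alpha$ has such an action. Part \ref{PartI} gives a positive answer for a large class of groups. Part \ref{PartII} shows that, for the weak rank, some restriction on the group is needed.

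\subsection{Part I. Recovering the rank from the dynamics}
By a {\bf free pmp action} we mean a free Borel action on a standard Borel space which preserves a Borel probability measure.

\begin{theorem}\label{T:main}
Let $G$ and $H$ be Polish groups. If the orbit equivalence relation of some free pmp action of $G$ is classifiable by $H$, then $\rk^*(G)\le\rk^*(H)$.
\end{theorem}

Every non-archimedean Polish group, viewed as a closed subgroup of $S_\infty$, has a free pmp action: its Bernoulli shift on the injective sequences in $[0,1]^{\N}$. So does the isometry group of every locally compact separable metric space \cite[Section 2]{KMPZ}.

\begin{corollary}\label{C:main}
Let $G$ be a Polish group with a free pmp action, and let $\alpha<\omega_1$. Then $G$ is weakly $\alpha$-balanced if and only if every $E^G_X$ is classifiable by a weakly $\alpha$-balanced group. If $\alpha$ is infinite, then $G$ is $\alpha$-balanced if and only if every $E^G_X$ is classifiable by an $\alpha$-balanced group.
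\end{corollary}

Thus, among these groups, $\rk^*$ is an invariant of classification strength in the sense of \cite{All}. The weak rank is the appropriate one at finite levels. For instance, $\mathrm{SL}_2(\mathbb{R})$ is not $2$-balanced, yet its actions are classifiable by countable groups \cite{Kec92}. Ding and Wang showed that a non-archimedean group is $\alpha$-CLI in their sense if and only if it is $(1+\alpha)$-balanced \cite{DW}, so the corollary also characterizes the infinite levels of their hierarchy. A precedent for Theorem \ref{T:main} is the theorem of Feldman and Ramsay that a Polish group with an essentially countable free pmp action is locally compact \cite{FR}.

The obstruction used in \cite{AP}, generic $\alpha$-unbalancedness, yields generic ergodicity against $\alpha$-balanced groups. That conclusion is too strong to hold in the setting of Theorem \ref{T:main}. Indeed, if $G$ has an infinite discrete quotient $\Gamma$, then the product of a free pmp action with the shift on $2^\Gamma$ is not even generically ergodic against $\Gamma$. We use a different obstruction. To each point $x$ of a Polish $G$-space we attach a \emph{local rank} $\rho(x)\le\rk^*(G)$, and we prove the following.

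\begin{theorem}\label{T:monotone}
Let $X$ be a Polish $G$-space, $Y$ a Polish $H$-space, and $f\colon X\to Y$ a Baire-measurable map whose restriction to a comeager set reduces $E^G_X$ to $E^H_Y$. Then $\rho(x)\le\rho(f(x))\le\rk^*(H)$ for comeager many $x\in X$.
\end{theorem}

\subsection{Part II. A group whose rank is invisible to its actions}
The theorems of Solecki and Thompson say that the two extreme cases of Corollary \ref{C:main} hold for all Polish groups. Nevertheless, without a hypothesis on $G$ the corollary fails at $\alpha=2$. Recall that an equivalence relation is {\bf essentially countable} if it is Borel reducible to a Borel equivalence relation with countable classes. By the Feldman--Moore theorem it is then classifiable by a countable group, and countable groups are $2$-balanced.

\begin{theorem}\label{T:counter}
There is an infinite-dimensional separable real quasi-Banach space $A$ with the following properties, where $\Z$ acts on $A$ by the dilations $a\mapsto2^na$.
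\begin{enumerate}
\item Every proper closed subgroup of $A$ is locally compact.
\item Every Borel action of $A$, or of $\Z\ltimes A$, on a standard Borel space induces an essentially countable equivalence relation.
\item $\Z\ltimes A$ is not weakly $2$-balanced.
\end{enumerate}
\end{theorem}

Kechris \cite{Kec92} asked whether a Polish group all of whose actions are essentially countable must be locally compact. This is known for Banach spaces \cite{Sol}, for non-CLI groups \cite{Tho}, and for isometry groups of locally compact separable metric spaces \cite{KMPZ}. By (2) it is false in general, even for abelian groups. By (1) the space $A$ is \emph{atomic}: it has no proper closed infinite-dimensional subspace. For the problem of whether such spaces exist, see \cite{Kal}.

Our construction builds on Kalton's twisted sum of $\mathbb{R}$ and $\ell_1$ without basic sequences \cite{Kal}, from which we take the use of entropy functions of lattice norms; see also \cite{OS}. We also use the mixed Tsirelson norms and averages of Argyros and Deliyanni \cite{AD}, the rapidly increasing sequences of \cite{Sch,GM}, and the coding of Maurey and Rosenthal \cite{MR}. We add two things. First, our estimates apply to sums with coefficients $\pm1$, which is all that recurrence in an action provides. Second, the kernel of our twisted sum is infinite-dimensional, and we identify it with a dense subspace of the quotient by a compact operator.

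The example has finite rank, and we have not been able to settle the following.

\begin{problem}
Does Corollary \ref{C:main} hold for all Polish groups when $\alpha$ is infinite?
\end{problem}

\part{Recovering the rank from the dynamics}\label{PartI}

Section \ref{S:local} introduces the local rank. Theorem \ref{T:monotone} is proved in Section \ref{S:reductions}, and Theorem \ref{T:main} in Section \ref{S:pmp}. We write $\forall^*$ for ``for comeager many'', and we refer to \cite{Kec95} for classical descriptive set theory.

\section{The local rank}\label{S:local}

Let $X$ be a Polish $G$-space and $V\subseteq_1G$. An infinite sequence $(z_n)$ in $X$ is {\bf $V$-separated} if $z_m\notin Vz_n$ whenever $n<m$.

\begin{definition}
For $x\in X$ and $V,U\subseteq_1G$, put $\rho_x(V,U)\le\beta$ if there is an open $O\ni x$ for which one of the following holds:
\begin{enumerate}
\item $Ux\cap O$ contains no $V$-separated sequence;
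\item there is $W\subseteq_1G$ so that $\rho_x(V,g^{-1}Wg)<\beta$ for all $g\in U$ with $gx\in O$.
\end{enumerate}
Let $\rho_x(V,U)$ be the least such $\beta$, or $\infty$ if there is none. The {\bf local rank} of $x$ is
\[\rho(x):=\sup\{\rho_x(V,G)+1\colon V\subseteq_1G\}.\]
\end{definition}

The failure of (1) is closely related to Hjorth's storminess \cite{Hj05}. By induction, none of $\rk(V,U)$, $\rk^*(V,U)$, $\rho_x(V,U)$ increases when we enlarge $V$ or shrink $U$. We use this without mention; in particular the witnesses $W$ can always be taken symmetric. Part (1) of the next lemma is essentially \cite[Proposition 7.2]{AP}.

\begin{lemma}\label{L:basic}
For every Polish $G$-space $X$ and every $x\in X$:
\begin{enumerate}
\item $\rk^*(G)\le\rk(G)\le1+\rk^*(G)$;
\item $\rho(x)\le\rk^*(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first inequality is clear. For symmetric $V,U$ we show by induction on $\rk^*(V,U)$ that
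\[\rk(V^3,U)\le1+\rk^*(V,U)\quad\text{and}\quad\rho_x(V^2,U)\le\rk^*(V,U).\]
If $U\subseteq FV$ with $F$ finite, then $U\subseteq VF^{-1}$. Hence $W:=\bigcap_{f\in F}fVf^{-1}$ satisfies $gWg^{-1}\subseteq V^3$ for all $g\in U$. Moreover, any infinite sequence in $Ux$ has two terms in the same set $Vf^{-1}x$, so it is not $V^2$-separated. In the inductive step, a symmetric witness $W$ for $\rk^*(V,U)$ witnesses both inequalities, with $O=X$.
\end{proof}

\section{The local rank under reductions}\label{S:reductions}

Fix $f\colon X\to Y$ as in Theorem \ref{T:monotone}. We need a two-sided form of Hjorth's orbit continuity lemma \cite[Lemma 3.17]{Hj00}; see also \cite{LP}.

\begin{lemma}\label{L:cont}
There is a comeager $C\subseteq X$ with the following properties.
\begin{enumerate}
\item $f$ is continuous on $C$, and every $x\in C$ satisfies $\forall^*g\;(gx\in C)$.
\item For open $N\subseteq H$, the condition $f(gx)\in Nf(x)$ defines a relatively open subset of $\{(g,x)\colon x,gx\in C\}$.
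\item For $x\in C$ and $V\subseteq_1G$ there are $V'\subseteq_1H$ and an open $O\ni x$ so that for all $z,z'\in O\cap C$, if $f(z')\in V'f(z)$ then $z'\in Vz$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X_0$ be a dense $G_\delta$ set on which $f$ is a continuous reduction. By the Jankov--von Neumann theorem there is a $\sigma(\mathbf{\Sigma}^1_1)$-measurable map $\varphi\colon H\cdot f(X_0)\to X_0$ with $f(\varphi(y))\in Hy$. Since $f$ is a reduction, $\varphi(hf(x))\in Gx$ for all $x\in X_0$ and $h\in H$. For $N$ and $M$ in countable bases of $H$ and $G$, the sets
\begin{align*}
P_N&:=\{(g,x)\colon x,gx\in X_0\text{ and }f(gx)\in Nf(x)\},\\
P'_M&:=\{(h,x)\colon x\in X_0\text{ and }\varphi(hf(x))\in Mx\}
\end{align*}
have the Baire property. Indeed, the first is analytic, and the second is the preimage of an analytic set under a Baire-measurable map. Choose comeager $D\subseteq G\times X$ and $D'\subseteq H\times X$ so that each $P_N\cap D$ is open in $D$ and each $P'_M\cap D'$ is open in $D'$. By the Kuratowski--Ulam theorem the sets
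\begin{align*}
C_0&:=\{x\in X_0\colon\forall^*g\;(g,x)\in D\text{ and }\forall^*h\;(h,x)\in D'\},\\
C&:=\{x\in C_0\colon\forall^*g\;gx\in C_0\}
\end{align*}
are comeager. Property (1) holds because $\{x\colon\forall^*g\;gx\in C_0\}$ is invariant.

For (2), let $(g_n,x_n)\to(g_\infty,x_\infty)$ with $x_n,g_nx_n\in C$ for all $n\le\infty$, and suppose that $f(g_\infty x_\infty)=hf(x_\infty)$ with $h\in N$. Pick $k\in G$ so that for all $n\le\infty$ we have $kx_n\in X_0$ and $(k,x_n),(kg_n^{-1},g_nx_n)\in D$. Write $f(kx_\infty)=af(x_\infty)$, and take basic $N_1\ni a$ and $N_2\ni ah^{-1}$ with $N_2^{-1}N_1\subseteq N$. Then $(k,x_n)\in P_{N_1}$ and $(kg_n^{-1},g_nx_n)\in P_{N_2}$ hold for $n=\infty$, and hence for all large $n$. For such $n$ we get $f(kx_n)\in N_1f(x_n)\cap N_2f(g_nx_n)$, so $f(g_nx_n)\in Nf(x_n)$.

For (3), it suffices to consider $z_n,z'_n\to x$ in $C$ with $f(z_n')=w_nf(z_n)$ and $w_n\to1_H$, and to show that $z'_n\in Vz_n$ for large $n$. Pick $h$ so that $(h,x)$ and all $(h,z_n')$, $(hw_n,z_n)$ lie in $D'$. Take a basic $M$ with $(h,x)\in P'_M$ and $M^{-1}M\subseteq V$. For large $n$, the point $\varphi(hf(z'_n))=\varphi(hw_nf(z_n))$ belongs to $Mz_n'\cap Mz_n$, so $z_n'\in Vz_n$.
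\end{proof}

\begin{proof}[Proof of Theorem \ref{T:monotone}]
Fix $x\in C$ and $V\subseteq_1G$, and set $y:=f(x)$. Take a symmetric $V_0\subseteq_1G$ with $V_0^3\subseteq V$, and let $V'$ and $O_0$ be given by Lemma \ref{L:cont}(3) for $x$ and $V_0$. Say that $U'\subseteq_1H$ {\bf controls} $U\subseteq_1G$ if $f(Ux\cap O\cap C)\subseteq U'y$ for some open $O\ni x$. Since $H$ controls $G$, the theorem follows from Lemma \ref{L:basic}(2) and the next claim.

\begin{claim}
If $U'$ controls $U$, then $\rho_x(V,U)\le\rho_y(V',U')$.
\end{claim}

We may assume that $\beta:=\rho_y(V',U')$ is an ordinal, and we induct on it. Let $O'\ni y$ witness the value $\beta$. Choose an open $O$ with $x\in O\subseteq O_0$ and
\[f(Ux\cap O\cap C)\subseteq U'y\cap O'.\]

Suppose that $\beta=0$ and that $(z_n)$ is $V$-separated in $Ux\cap O$. By Lemma \ref{L:cont}(1) there are $z'_n\in V_0z_n\cap Ux\cap O\cap C$. This sequence is $V_0$-separated, so $(f(z_n'))$ is $V'$-separated in $U'y\cap O'$. This is a contradiction, and therefore $\rho_x(V,U)=0$.

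Suppose that $\beta>0$, with witnesses $O'$ and $W'$. Take a symmetric $W_1\subseteq_1H$ with $W_1^2\subseteq W'$. Applying Lemma \ref{L:cont}(2) at $(1_G,x)$ and shrinking $O$, we find $W\subseteq_1G$ so that
\begin{equation}\label{E:small}
f(wz)\in W_1f(z)\quad\text{whenever }w\in W,\ z\in O\cap C,\ wz\in C.
\end{equation}
Consider first $g\in U$ with $gx\in O\cap C$. Then $f(gx)=hy\in O'$ for some $h\in U'$. We check that $h^{-1}W'h$ controls $g^{-1}Wg$. By Lemma \ref{L:cont}(2) there are open $M\ni g$ and $O_g\ni x$ so that $f(g'z)\in W_1hf(z)$ whenever $g'\in M$, $z\in O_g\cap C$ and $g'z\in C$. Let $z=g^{-1}wgx\in O_g\cap C$ with $w\in W$. Choose $g'\in M$ with $g'z\in C$ and $g'g^{-1}w\in W$. As $g'z=(g'g^{-1}w)gx$, we get $f(g'z)\in W_1hy$ from \eqref{E:small}. Hence $f(z)\in h^{-1}W_1^2hy$, as required. The inductive hypothesis now gives
\[\rho_x(V,g^{-1}Wg)\le\rho_y(V',h^{-1}W'h)<\beta.\]
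Finally, let $W_0\subseteq_1G$ be symmetric with $W_0^3\subseteq W$. For any $g_0\in U$ with $g_0x\in O$ there is $g\in U\cap W_0g_0$ with $gx\in O\cap C$, and then $g_0^{-1}W_0g_0\subseteq g^{-1}Wg$. So $O$ and $W_0$ witness that $\rho_x(V,U)\le\beta$.
\end{proof}

\section{The proof of Theorem \ref{T:main}}\label{S:pmp}

\begin{theorem}\label{T:generic}
Let $X$ be a Polish $G$-space with an invariant Borel probability measure of full support, in which comeager many points have trivial stabilizer. Then $\rho(x)=\rk^*(G)$ for comeager many $x\in X$.
\end{theorem}
\begin{proof}
Call $P\subseteq G$ {\bf wide} if there is an infinite sequence $(g_n)$ so that, for all $n<m$, either $g_mg_n^{-1}$ or its inverse lies in $P$. In this case, for every nonempty open $O$, two of the sets $g_n^{-1}O$ intersect, since they all have the same positive measure. Hence $O\cap P^{-1}O\ne\emptyset$. Applying this to the open subsets of $O$, we see that $O\cap P^{-1}O$ is open and dense in $O$. So comeager many $x$ are {\bf $P$-recurrent}: for every open $O\ni x$ there is $g\in P$ with $gx\in O$.

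Fix a countable dense subgroup $G_0\le G$. Let $\mcV$ be a countable basis of symmetric open neighborhoods of $1_G$ which contains $G$ and is closed under conjugation by $G_0$. For $V,U,W\in\mcV$, finite $F\subseteq G_0$ and ordinals $\beta$, set
\begin{align*}
P(V,U,F)&:=(G_0\cap U^2)\setminus VF,\\
P(V,U,W,\beta)&:=\{g\in G_0\cap U^2\colon\rk^*(V^2,g^{-1}Wg)\ge\beta\}.
\end{align*}
The latter are subsets of $G_0$ which decrease with $\beta$, so only countably many distinct sets occur. Let $x$ have trivial stabilizer and be $P$-recurrent for each wide $P$ among them. By Lemma \ref{L:basic}(2) it suffices to prove the following.

\begin{claim}
For all $V,U\in\mcV$ we have $\rk^*(V^2,U)\le\rho_x(V,U^2)$.
\end{claim}

We induct on $\beta:=\rho_x(V,U^2)$, which we may assume to be an ordinal. For the case $\beta=0$, suppose that $\rk^*(V^2,U)>0$. By symmetry, $U\not\subseteq V^2F'$ for every finite $F'$. As $\overline{VF'}\subseteq V^2F'$, also $G_0\cap U\not\subseteq VF'$. So for finite $F\subseteq G_0$ we can recursively choose $g_m\in(G_0\cap U)\setminus\bigcup_{n<m}VFg_n$, which shows that $P(V,U,F)$ is wide. Given an open $O\ni x$, we can therefore recursively choose $u_k\in P(V,U,\{u_1,\dots,u_{k-1}\})$ with $u_kx\in O$. Since $x$ has trivial stabilizer, $(u_kx)$ is $V$-separated in $U^2x\cap O$. Thus $\beta>0$.

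Now let $\beta>0$ be witnessed by $O$ and $W$, and take $W_0\in\mcV$ with $W_0^2\subseteq W$. If $g\in G_0\cap U^2$ and $gx\in O$, then the inductive hypothesis gives
\[\rk^*(V^2,g^{-1}W_0g)\le\rho_x(V,g^{-1}W_0^2g)<\beta.\]
So $x$ is not recurrent for $P:=P(V,U,W_0,\beta)$, and hence $P$ is not wide.

Assume towards a contradiction that $\rk^*(V^2,U)>\beta$. Then for every $W_1\subseteq_1G$ there is $g\in G_0\cap U$ with $\rk^*(V^2,gW_1g^{-1})\ge\beta$. To see this, take a symmetric $W_2$ with $W_2^3\subseteq W_1$, then $g'\in U$ with $\rk^*(V^2,g'W_2g'^{-1})\ge\beta$, and then any $g\in G_0\cap U\cap g'W_2$. Recursively, let $g_m$ be such an element for $W_1:=\bigcap_{n<m}g_n^{-1}W_0g_n$. For $n<m$ and $g:=g_ng_m^{-1}$ we have $g^{-1}W_0g\supseteq g_mW_1g_m^{-1}$, so $g\in P$. Thus $P$ is wide, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By \cite[Theorem 5.2.1]{BK} every Borel action of $G$ is Borel isomorphic to a continuous action on a Polish space. The support of the invariant measure is closed and invariant. Apply Theorems \ref{T:generic} and \ref{T:monotone} to it.
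\end{proof}

Corollary \ref{C:main} follows from Theorem \ref{T:main} and Lemma \ref{L:basic}(1).

\part{A group whose rank is invisible to its actions}\label{PartII}

In Section \ref{S:pmp}, the invariant measure served only to produce recurrence. We now build a group in which non-compact recurrence at all small scales forces a point to be fixed. Section \ref{S:twisted} defines a twisted sum of $\ell_1$ with itself. Sections \ref{S:coded} and \ref{S:drift} show that signed sums of its small vectors drift in prescribed directions. Theorem \ref{T:counter} is derived in Section \ref{S:final}.

\subsection*{Definitions and notation}
Let $\N=\{1,2,\dots\}$, and let $c_{00}\subseteq\ell_1$ be the space of finitely supported real sequences, with unit vectors $e_i$. We write $y^+,y^-$ for the positive and negative parts of $y$, and $By$ for its restriction to $B\subseteq\N$. The {\bf range} of $y\neq0$ is the least interval containing $\supp y$. For sets, $B<B'$ means $\max B<\min B'$; for vectors, $<$ refers to their supports. A {\bf lattice norm} on $c_{00}$ is a norm which is monotone in the absolute values of the coordinates.

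The Schreier family $\mcS_0$ consists of the subsets of $\N$ with at most one element. The family $\mcS_{n+1}$ consists of $\emptyset$ and all unions of sets $S_1<\dots<S_d$ in $\mcS_n$ with $d\le\min S_1$. These families increase with $n$, and each is closed under taking subsets and under order-preserving moves of elements to the right. If $S_1<\dots<S_d$ lie in $\mcS_l$ and their minima form a set in $\mcS_k$, then their union lies in $\mcS_{k+l}$. A sequence of intervals $E_1<\dots<E_d$ is {\bf $n$-admissible} if $\{\min E_j\colon j\le d\}\in\mcS_n$. A sequence of vectors is $n$-admissible if its sequence of ranges is.

Put $\theta_n:=1/(n+1)$. Let $\|\cdot\|$ be the mixed Tsirelson norm \cite{AD} given by
\[\|x\|=\max\Big\{\|x\|_\infty,\ \max_{n\ge1}p_n(x)\Big\},\qquad p_n(x):=\theta_n\|x\|_{[n]},\qquad\|x\|_{[n]}:=\max\sum_j\|E_jx\|,\]
where the last maximum is over all $n$-admissible $(E_j)$. It is the increasing limit of the norms obtained by iterating this formula from $\|\cdot\|_\infty$. All these norms are lattice norms bounded by $\|\cdot\|_1$. The norms $\|\cdot\|_{[n]}$ increase with $n$, and $\|x\|\le\|x\|_{[n]}\le(n+1)\|x\|$.

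\section{A twisted sum}\label{S:twisted}

For nonnegative $h,x\in c_{00}$ with the same support, and for a lattice norm $N$, let
\[\En(h,x):=\sum_{i\in\supp h}h_i\ln(x_i/h_i),\qquad\Psi_N(h):=\max_x\big(\En(h,x)-N(x)\big).\]
The maximum is attained, and by rescaling we see that each maximizer has $N(x)=\|h\|_1$. The function $\Psi_N$ is positively homogeneous, and it decreases as $N$ increases. We write $\Psi$ and $\Psi_{[n]}$ when $N$ is $\|\cdot\|$ and $\|\cdot\|_{[n]}$, respectively.

\begin{lemma}\label{L:entropy}
Let $h=h_1+\dots+h_d$, where the $h_r$ are nonnegative vectors.
\begin{enumerate}
\item $0\le\Psi_N(h)-\sum_r\Psi_N(h_r)\le\|h\|_1\ln d$.
\item Suppose that the $h_r$ have disjoint supports $B_r$, and that $N(x)\ge\theta\sum_rN_r(B_rx)$ for all $x$, where the $N_r$ are lattice norms. Then $\Psi_N(h)\le\sum_r\Psi_{N_r}(h_r)+\|h\|_1\ln(1/\theta)$.
\item If the $h_r$ are supported in the terms of an $n$-admissible sequence, then $\Psi(h)\le\Psi_{p_n}(h)\le\sum_r\Psi(h_r)+\|h\|_1\ln(n+1)$.
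\end{enumerate}
\end{lemma}
\begin{proof}
The lower bound in (1) follows from the triangle inequality and the log-sum inequality $\En(h,\sum x_r)\ge\sum\En(h_r,x_r)$. For the upper bounds, given $x$, define $x_r:=xh_r/h$ coordinatewise on $\supp h$. If $N(x)\ge\theta\sum N_r(x_r)$, then
\[\En(h,x)-N(x)\le\sum_r\big(\En(h_r,\theta x_r)-N_r(\theta x_r)\big)+\|h\|_1\ln(1/\theta).\]
This gives (2), and also (1) by taking $N_r=N$ and $\theta=1/d$. Part (3) follows from (2).
\end{proof}

Let $J:=\{2^{2^j}-1\colon j\ge1\}$. For each $L\ge2$, fix an injection $\tau_L$ from the set of finite sequences of finite subsets of $\N$ into $\{n\in J\colon n\ge L^2\}$. Define a lattice norm
\[N_L(x):=\sup_{B_1,\dots,B_L}\ \sum_{l=1}^Lp_{\tau_L(B_1,\dots,B_{l-1})}(B_lx),\]
where the $B_l$ range over finite sets. Then $\theta_{\tau_L(\emptyset)}\|x\|\le N_L(x)\le L\|x\|$. For $y\in c_{00}$ put
\begin{align*}
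\Theta_L(y)&:=\big(\Psi_{N_L}(y^+)-\Psi_{N_L}(y^-)\big)-\big(\Psi(y^+)-\Psi(y^-)\big),\\
\Omega_L(y)&:=\Theta_L(y)-\sum_iy_i\Theta_L(e_i).
\end{align*}
The map $\Omega_L$ is homogeneous and vanishes on each $e_i$. Since $N_L$ and $\|\cdot\|$ are equivalent, there is a constant $K_L$ with $|\Omega_L(y)|\le K_L\|y\|_1$. If $y$ is the sum of disjointly supported vectors $y_1,\dots,y_d$, then Lemma \ref{L:entropy}(1) gives
\begin{equation}\label{E:disjoint}
\Big|\Omega_L(y)-\sum_r\Omega_L(y_r)\Big|\le\|y\|_1\ln d.
\end{equation}
For arbitrary $y,y'$, apply the same lemma to both sides of $y^++y'^++(y+y')^-=y^-+y'^-+(y+y')^+$. This vector has $\ell_1$-norm at most $\|y\|_1+\|y'\|_1$, and $2\ln3<3$, so
\begin{equation}\label{E:quasi}
|\Omega_L(y+y')-\Omega_L(y)-\Omega_L(y')|\le3(\|y\|_1+\|y'\|_1).
\end{equation}

Set $L_0:=1$. For $t\ge1$, put $\eps_t:=2^{-t}/L_{t-1}$ and choose $L_t>L_{t-1}$ so large that
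\begin{equation}\label{E:lacunary}
\eps_t\ln L_t\ge t\Big(1+\sum_{1\le s<t}K_{L_s}\Big).
\end{equation}
Let $\nu\colon\N\to\N$ take every value infinitely often, and define
\[\Omega(y):=\sum_t\eps_t\Omega_{L_t}(y)e_{\nu(t)},\qquad\mcC:=\Big\{\sum_t\eps_t\xi_te_{\nu(t)}\colon|\xi_t|\le1\Big\}.\]
The first series converges in $\ell_1$, by \eqref{E:disjoint} applied to the coordinates of $y$. The set $\mcC$ is a compact, convex, symmetric subset of the unit ball of $\ell_1$.

Let $Z:=\ell_1\times c_{00}$. For $u=(c,y)\in Z$ define its {\bf mass}, {\bf deviation} and {\bf quasi-norm} by
\[m(u):=\|y\|_1,\qquad\dev u:=c-\Omega(y),\qquad q(u):=m(u)+\|\dev u\|_1.\]
The support and range of $u$ are those of $y$. By \eqref{E:quasi} we have $q(u+u')\le4(q(u)+q(u'))$. By \eqref{E:disjoint}, if $u$ is the sum of disjointly supported $u_1,\dots,u_d$, then
\begin{equation}\label{E:dev}
\dev u-\sum_r\dev u_r\in(\ln d)\,m(u)\,\mcC.
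\end{equation}

\begin{definition}
A vector $u\in Z$ is {\bf $\delta$-tame} if the distance from $\dev u$ to $m(u)\mcC$ is less than $\delta$. A set $\mcA\subseteq Z$ is {\bf $\mu$-rich} if, for all $\delta>0$ and $M\in\N$, it contains a $\delta$-tame $u$ with $\min\supp u>M$ and $\mu\le m(u)\le2\mu$. It is {\bf rich} if it is $\mu$-rich for all $\mu>0$.

Given $u_1<u_2<\cdots$ in $Z$, let $\mcU$ be the set of all sums $\sum_{i\in I}\pm u_i$ with $I$ finite and nonempty. We call $\mcU$ a {\bf system} if it is $\mu$-rich for arbitrarily small $\mu>0$.
\end{definition}

A system is symmetric and closed under sums of disjointly supported elements. The next two sections prove the following.

\begin{proposition}\label{P:drift}
For every system $\mcU$, every $k\in\N$ and all $r_0,\delta>0$, there are $u\in\mcU$ and $r\in[r_0,6r_0]$ with $q\big(u-(re_k,0)\big)<\delta$.
\end{proposition}

\section{Averages and coded vectors}\label{S:coded}

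Fix a system $\mcU$.

\subsection{The averaging lemma}
Let $\mcA_1\supseteq\mcA_2\supseteq\cdots$ be symmetric subsets of $\mcU$. For $n,M\in\N$ and $\eps>0$, let $\Av(n,\eps,M)$ be the set of all sums $u$ of $n$-admissible sequences $u_1<\dots<u_d$, supported beyond $M$, such that:
\begin{enumerate}
\item[(A1)] $u_r\in\mcA_{M_{r-1}}$ for all $r$, where $M_0:=M$ and $M_r:=\max\supp u_r$;
\item[(A2)] for each $S\in\mcS_{n-1}$, the $u_r$ whose ranges meet $S$ have total mass at most $\eps m(u)$.
\end{enumerate}
We call the $u_r$ the {\bf pieces} of $u$.

\begin{lemma}\label{L:average}
Suppose that there are arbitrarily small $\mu>0$ for which all the sets $\mcA_M$ are $\mu$-rich. Then every $\Av(n,\eps,M)$ is rich.
\end{lemma}
\begin{proof}
Let $\Av(0,\eps,M)$ consist of the elements of $\mcA_M$ supported beyond $M$, each being its own only piece. Let $n\ge0$, and assume that for arbitrarily small $\mu'$ all the sets $\Av(n,\cdot,\cdot)$ are $\mu'$-rich. Given $\mu,\eps,\delta,M,M'$, we find a $\delta$-tame $w\in\Av(n+1,\eps,M)$, supported beyond $M'$, with mass in $[\mu,2\mu]$.

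Take such a $\mu'\le\min(\mu,\eps\mu)/4$ and an integer $R_0\ge\max(M,M',2\mu/\mu')$. Recursively choose $2^{-i}$-tame vectors
\[v_i\in\Av(n,2^{-i}/R_{i-1},R_{i-1})\quad\text{with}\quad\mu'\le m(v_i)\le2\mu',\qquad R_i:=\max\supp v_i.\]
Split $(v_i)$ into consecutive groups whose sums $w_1<w_2<\cdots$ have masses in $[\mu/2,\mu]$. Each group has at most $\mu/\mu'$ terms. By \eqref{E:dev}, the distance from $\dev w_j$ to the compact set $\mu(1+\ln(\mu/\mu'))\mcC$ tends to $0$. So there are $j<j'$ with $\|\dev w_j-\dev w_{j'}\|_1<\delta$. By \eqref{E:dev} again, $w:=w_j-w_{j'}$ is $\delta$-tame. Its mass is in $[\mu,2\mu]$.

The vector $w$ is a signed sum of at most $R_0$ of the $v_i$. Their pieces, with these signs, form an $(n+1)$-admissible sequence satisfying (A1). For (A2), let $S\in\mcS_n$, and let $v_i$ be the first of these terms whose range meets $S$. If $n=0$, it is the only one. If $n\ge1$, then $S$ is a union of at most $\min S\le R_i$ members of $\mcS_{n-1}$. Hence for $l>i$, the pieces of $v_l$ whose ranges meet $S$ have total mass at most $2^{-l}\cdot2\mu'$. In both cases the total is at most $4\mu'\le\eps m(w)$.
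\end{proof}

\subsection{Flat vectors}
We use the following notation twice. Let $I_1<\dots<I_d$ be intervals, and let $x_r\in c_{00}$ be supported in $I_r$, with $\|x_r\|\le\lambda_r$. For $R\subseteq\{1,\dots,d\}$ put
\[x_R:=\sum_{r\in R}x_r,\qquad\lambda_R:=\sum_{r\in R}\lambda_r,\qquad\sigma_k(R):=\max_{S\in\mcS_k}\ \sum_{r\in R,\ I_r\cap S\ne\emptyset}\lambda_r.\]

\begin{lemma}\label{L:split}
For all $R$ and $k\ge1$ there are disjoint $R_1,\dots,R_s\subseteq R$ with
\[\|x_R\|_{[k]}\le\sum_j\|x_{R_j}\|+(k+1)\sigma_k(R)\quad\text{and}\quad\sum_j\sigma_l(R_j)\le\sigma_{k+l}(R)\ \text{ for all }l\ge0.\]
\end{lemma}
\begin{proof}
Let $E_1<\dots<E_s$ attain $\|x_R\|_{[k]}$, and let $S$ be the set of their minima. Extend them to the right so that they are adjacent and $\max E_s\ge\max I_d$. Put $R_j:=\{r\in R\colon I_r\subseteq E_j\setminus S\}$. Any other $r\in R$ either has $I_r<E_1$ and contributes nothing, or has $I_r\cap S\neq\emptyset$ and contributes at most $\|x_r\|_{[k]}\le(k+1)\lambda_r$. For the second inequality, a set attaining $\sigma_l(R_j)$ can be taken inside $E_j$, and the union of these sets lies in $\mcS_{k+l}$.
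\end{proof}

For $u=(c,y)$ write $\overline\Psi(u):=\Psi(y^+)+\Psi(y^-)$, and define $\overline\Psi_{[k]}(u)$ likewise. We say that $u$ is {\bf $k$-flat} if $\overline\Psi(u)\le\overline\Psi_{[k]}(u)+3m(u)$. This condition becomes stronger as $k$ grows. Since $\Psi_{[k]}\le\Psi$, it implies that $\Psi(y^\pm)\le\Psi_{[k]}(y^\pm)+3m(u)$ for both signs.

\begin{lemma}\label{L:flat}
For every $k\in\N$, the set of $k$-flat elements of $\mcU$ is rich.
\end{lemma}
\begin{proof}
Let $\mcG:=\{u\in\mcU\colon\overline\Psi(u)\le\overline\Psi_{[k]}(u)+2m(u)\}$. By Lemma \ref{L:entropy}(1) and (3), the sum of a $1$-admissible sequence in $\mcG$ is $k$-flat. So if $\mcG$ is $\mu$-rich for arbitrarily small $\mu$, we are done by Lemma \ref{L:average}.

Suppose not. Then for all small enough $\mu$, removing $\mcG$ from a $\mu$-rich set leaves a $\mu$-rich set. Put $\mcB_0:=\mcU$ and
\[\mcB_{t+1}:=\Av\big(k+1,\tfrac1{2k+2},1\big)\setminus\mcG,\]
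where the averages are formed with $\mcA_M=\mcB_t$ for all $M$. By Lemma \ref{L:average} and induction, each $\mcB_t$ is symmetric and $\mu$-rich for arbitrarily small $\mu$.

Let $u=(c,y)\in\mcB_{t+1}$ have pieces $u_r=(c_r,y_r)$, and fix a sign. Let $x_r$ be a maximizer for $\Psi(y_r^\pm)$, so that $\|x_r\|\le m(u_r)$. Lemma \ref{L:split} and (A2) give $\|\sum x_r\|_{[k]}\le\sum\|x_r\|+m(u)/2$. Hence $\Psi_{[k]}(y^\pm)\ge\sum\Psi(y_r^\pm)-m(u)/2$. Adding over both signs and using $u\notin\mcG$, we obtain
\[\overline\Psi(u)\ge\sum_r\overline\Psi(u_r)+m(u).\]
Iterating, any $u\in\mcB_t$ is the sum of a $t(k+1)$-admissible sequence $(v_s)$ with $\overline\Psi(u)\ge\sum_s\overline\Psi(v_s)+t\,m(u)$. Lemma \ref{L:entropy}(3) then gives $t\le\ln(t(k+1)+1)$, which is false for large $t$.
\end{proof}

\subsection{Coded vectors}

\begin{definition}
Let $n\in J$. A vector $u=(c,y)$ is {\bf $n$-coded} if for each $h\in\{y^+,y^-\}$ there is a nonnegative $z$, with the same support as $h$, such that:
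\begin{enumerate}
\item[(C1)] $\En(h,z)\ge\Psi_{p_n}(h)-3m(u)$;
\item[(C2)] $\|z\|\le3m(u)$, and $p_k(z)\le3\theta_{\min(k,n)}m(u)$ for all $k\in J\setminus\{n\}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L:coded}
For every $n\in J$, the set of $n$-coded elements of $\mcU$ is rich.
\end{lemma}
\begin{proof}
Put $\eps:=\theta_n^2$, and let $\mcA_M$ be the set of $(M/\eps)$-flat elements of $\mcU$. By Lemmas \ref{L:flat} and \ref{L:average} it suffices to show that each $u\in\Av(n,\eps,1)$ is $n$-coded.

Let $u$ have pieces $u_r=(c_r,y_r)$, with ranges $I_r$ and masses $\lambda_r$, and put $\lambda:=m(u)$. Fix a sign, and let $h_r:=y_r^\pm$ and $h:=\sum h_r$. With $M_r$ as in (A1), set $j_r:=M_{r-1}/\eps$ for $1\le r\le d+1$. Let $x_r$ be a maximizer for $\Psi_{[j_r]}(h_r)$, so that $\|x_r\|\le\|x_r\|_{[j_r]}\le\lambda_r$. Put $x:=\sum x_r$ and $z:=(n+1)x$. By flatness and Lemma \ref{L:entropy}(3),
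\[\En(h,z)\ge\sum_r\big(\Psi(h_r)-3\lambda_r\big)+\|h\|_1\ln(n+1)\ge\Psi_{p_n}(h)-3\lambda,\]
which is (C1).

If $k\le j_r$, then $p_k(x_r)\le\theta_k\lambda_r$. If $k>j_{r+1}$, then $p_k(x_r)\le\theta_k\|x_r\|_1\le\theta_kM_r\lambda_r\le\eps\lambda_r$. For each $k$, at most one $r$ falls under neither case. So for all $R$ and $k\ge1$,
\begin{equation}\label{E:ris}
p_k(x_R)\le\max(\theta_k,\eps)\lambda_R+\sigma_0(R).
\end{equation}

\begin{claim}
For all $R$ and all $0\le l<n$ we have $\|x_R\|\le\theta_l\lambda_R+2\sigma_l(R)$.
\end{claim}
\begin{proof}[Proof of Claim]
We induct on $l$. The case $l=0$ is the triangle inequality. Let $l\ge1$. If $\|x_R\|=\|x_R\|_\infty$, then $\|x_R\|\le\sigma_0(R)$. If $\|x_R\|=p_k(x_R)$ with $k\ge l$, use \eqref{E:ris}. If $\|x_R\|=p_k(x_R)$ with $1\le k<l$, then Lemma \ref{L:split} and the inductive hypothesis for $l-k$ give
\[\|x_R\|\le\theta_k\big(\theta_{l-k}\lambda_R+2\sigma_l(R)\big)+\sigma_k(R).\]
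This suffices, since $\theta_k\theta_{l-k}\le\theta_l$ and $\theta_k\le1/2$.
\end{proof}

Let $1\le k\le(n-1)/2$. Lemma \ref{L:split}, the claim for $l=n-1-k$, and (A2) give
\[\|x\|\le\|x\|_{[k]}\le\theta_{n-1-k}\lambda+(k+3)\eps\lambda\le3\theta_n\lambda.\]
This range of $k$ includes $1$ and all $k<n$ in $J$. If $k>n$ is in $J$, then $\theta_k\le\eps$, so $p_k(x)\le2\eps\lambda$ by \eqref{E:ris} and (A2). Multiplying by $n+1$, we get (C2).
\end{proof}

\section{The proof of Proposition \ref{P:drift}}\label{S:drift}

Take a large $t$ with $\nu(t)=k$, and put $L:=L_t$, $\Lambda:=\eps_t\ln L$ and $\mu:=3r_0/(\Lambda L)$. By Lemma \ref{L:coded} we can recursively choose $\mu$-tame vectors $b_1<\dots<b_L$ in $\mcU$, supported beyond $L$, so that $b_i=(c_i,y_i)$ has mass $m_i\in[\mu,2\mu]$ and is $n_i$-coded, where
\[n_i:=\tau_L(P_1,\dots,P_{i-1}),\qquad P_i:=\supp y_i^+.\]
Replacing $b_i$ by $-b_i$ when it is chosen, we also arrange that $\|y_i^-\|_1\ge m_i/2$. Let $z_i^\pm$ satisfy (C1) and (C2) for $y_i^\pm$. Put $u=(c,y):=\sum b_i\in\mcU$ and $m:=m(u)$, so that $3r_0\le\Lambda m\le6r_0$.

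\begin{claim}\label{Cl:gap}
The numbers $\partial^\pm:=\Psi_{N_L}(y^\pm)-\sum_i\Psi_{N_L}(y_i^\pm)$ satisfy
\[\partial^+\le9m\qquad\text{and}\qquad\partial^-\ge\big(\tfrac12\ln L-12\big)m.\]
\end{claim}
\begin{proof}[Proof of Claim]
For any finite sets $B_1,\dots,B_L$, the numbers $k_l:=\tau_L(B_1,\dots,B_{l-1})$ are distinct and at least $L^2$. By (C2), $p_{k_l}(B_lz_i^\pm)$ is always at most $3m_i$, and it is at most $3m_i/L^2$ when $k_l\ne n_i$.

It follows that $N_L(z_i^+)\le6m_i$, so $\Psi_{N_L}(y_i^+)\ge\Psi_{p_{n_i}}(y_i^+)-9m_i$ by (C1). On the other hand $N_L(x)\ge\sum_ip_{n_i}(P_ix)$ for all $x$, so $\Psi_{N_L}(y^+)\le\sum_i\Psi_{p_{n_i}}(y_i^+)$ by Lemma \ref{L:entropy}(2). This proves the first inequality.

For the second, let $z:=\sum_iz_i^-$ and consider $\sum_{l,i}p_{k_l}(B_lz_i^-)$. The terms with $k_l\ne n_i$ add up to at most $3m/L$. If $k_l=n_i$, then $l=i$ and $(B_1,\dots,B_{i-1})=(P_1,\dots,P_{i-1})$, since $\tau_L$ is injective. Hence for every such $i$ except the largest, $B_i=P_i$ is disjoint from $\supp z_i^-$, and the term vanishes. The remaining term is at most $6\mu\le6m/L$. Thus $N_L(Lz)\le9m$, and (C1) gives
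\[\Psi_{N_L}(y^-)\ge\En(y^-,Lz)-9m\ge\sum_i\Psi_{p_{n_i}}(y_i^-)+\|y^-\|_1\ln L-12m.\]
Finally $N_L\ge p_{n_i}$, as we may follow $P_1,\dots,P_{i-1}$ by any finite set. So $\Psi_{p_{n_i}}\ge\Psi_{N_L}$, and the second inequality follows.
\end{proof}

The sequence $(y_i)$ is $1$-admissible. So by Lemma \ref{L:entropy}, the analogues of $\partial^\pm$ for $\Psi$ lie in $[0,m\ln2]$. Set $D_s:=\sum_i\Omega_{L_s}(y_i)-\Omega_{L_s}(y)$. Claim \ref{Cl:gap} and \eqref{E:disjoint} give
\[\big(\tfrac12\ln L-22\big)m\le D_t\le m\ln L.\]
Therefore, if $t$ is large, $r:=\eps_tD_t$ lies in $[\Lambda m/3,\Lambda m]\subseteq[r_0,6r_0]$. Now
\[\dev u-re_k=\sum_i\dev b_i+\sum_{s\ne t}\eps_sD_se_{\nu(s)}.\]
By tameness, $\|\dev b_i\|_1\le2m_i$. For $s<t$ we have $|D_s|\le2K_{L_s}m$. For $s>t$ we have $\eps_s|D_s|\le\eps_sm\ln L\le2^{-s}m$. Using \eqref{E:lacunary}, we conclude that
\[q\big(u-(re_k,0)\big)=m+\|\dev u-re_k\|_1\le4m\Big(1+\sum_{1\le s<t}K_{L_s}\Big)\le\frac{4\Lambda m}{t}\le\frac{24r_0}t.\]
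This is less than $\delta$ for large $t$.\qed

\section{The proof of Theorem \ref{T:counter}}\label{S:final}

\subsection{The space $A$}
By the Aoki--Rolewicz theorem \cite{KPR}, there are $\kappa\in(0,1]$ and a subadditive function $[\,\cdot\,]$ on $Z$ which satisfies $[\xi u]=|\xi|^\kappa[u]$ and is within constant factors of $q^\kappa$. Below, $K$ denotes various constants which depend only on these data.

Let $\iota\colon\ell_1\to Z$ be the isometry $c\mapsto(c,0)$. For $\gamma>0$, let $T\colon c_{00}\to Z$ be the linear map with $Te_k=(0,\gamma2^{-k}e_k)$. As $\Omega(e_k)=0$, we have $q(Te_k)=\gamma2^{-k}$. The subadditivity of $[\,\cdot\,]$ gives
\begin{equation}\label{E:tail}
q(Tc)\le K\gamma2^{-M}\|c\|_1\quad\text{if $c$ is supported beyond }M\ge0.
\end{equation}
Fix $\gamma$ so small that $q(Tc)\le\|c\|_1/8$ for all $c$.

\begin{definition}
Let $A$ be the Hausdorff completion of $Z$ with respect to
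\[\|u\|_A:=\inf\{[u+\iota c-Tc]\colon c\in c_{00}\},\]
and let $Q\colon Z\to A$ be the canonical linear map. We write $B(s):=\{a\in A\colon\|a\|_A<s\}$.
\end{definition}

The function $\|\cdot\|_A$ is subadditive and $\kappa$-homogeneous, so $A$ is a quasi-Banach space. Since $Q\iota=QT$ on $c_{00}$, the vectors $Q\iota e_k$ span a dense subspace. In particular $A$ is a Polish group. By \eqref{E:tail}, the bounded operator $Q\iota\colon\ell_1\to A$ is a uniform limit of finite rank operators, so it is compact.

\begin{lemma}\label{L:infinite}
No ball $B(s)$ is totally bounded. Hence $A$ is infinite-dimensional.
\end{lemma}
\begin{proof}
Let $w:=(0,e_k-e_l)$ with $k\ne l$, so that $q(w)\le4$. Suppose that $v=\iota c-Tc$ satisfies $q(w+v)\le1$. Then $q(v)\le20$ and $\|c\|_1=q(v+Tc)\le80+\|c\|_1/2$, so $\|c\|_1\le160$. Therefore
\[1\ge m(w+v)\ge2-160\gamma(2^{-k}+2^{-l}),\]
which is impossible when $k$ and $l$ are large. So a tail of the bounded sequence $Q(0,e_k)$ is uniformly separated. The lemma follows by dilation.
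\end{proof}

For $y\in c_{00}$ put $\widehat y:=(\Omega(y),y)$, so that $\dev\widehat y=0$ and $q(\widehat y)=\|y\|_1$.

\begin{lemma}\label{L:blocks}
Every sequence in $B(s)$ without convergent subsequences has a subsequence of the form $a+Q\widehat y_n+o(1)$, where $a\in A$, $y_1<y_2<\cdots$, and $\|y_n\|_1\to\eta\in(0,Ks^{1/\kappa}]$.
\end{lemma}
\begin{proof}
Up to a null sequence, the given sequence is $Q(c_n,x_n)$ with $q(c_n,x_n)\le Ks^{1/\kappa}$. Pass to a subsequence along which $x_n$ converges coordinatewise. After passing to a further subsequence, we can cut $x_n$ into an initial part $x_n'$ and a tail $y_n$, so that $(x_n')$ converges in $\ell_1$, the nonzero $y_n$ have successive supports, and $\|y_n\|_1\to\eta\le Ks^{1/\kappa}$.

The vectors $v_n:=(c_n,x_n)-\widehat y_n$ are bounded. Moreover $v_n-v_l=\widehat w+\iota c$, where $w=x_n'-x_l'$ and $\|c\|_1\le q(v_n-v_l)$. Since $(x_n')$ is Cauchy and $Q\iota$ is compact, $(Qv_n)$ is totally bounded. Pass to a subsequence with $Qv_n\to a$. As the original sequence has no convergent subsequence, $\eta>0$.
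\end{proof}

\subsection{Recurrence in $A$-spaces}
For a Polish $A$-space $X$, let $X_s$ be the set of all $x$ such that every sequence $(a_n)$ in $B(s)$ with $a_nx\to x$ has a convergent subsequence.

\begin{proposition}\label{P:recurrence}
If $x\notin X_s$ for all $s>0$, then $x$ is fixed by $A$.
\end{proposition}
\begin{proof}
By Lemma \ref{L:blocks}, for each $j$ there are $a^j\in A$ and $y^j_1<y^j_2<\cdots$ such that $a^j_n:=a^j+Q\widehat y^{\,j}_n$ satisfies $a_n^jx\to x$, and $\|y_n^j\|_1\to\eta_j$, where $0<\eta_j\to0$.

Let $O\ni x$ be open, and let $j(\cdot)$ take every value infinitely often. We recursively choose $g_1,g_2,\ldots\in A$, with $g_{2i-1}$ and $g_{2i}$ taken from the sequence $(a_n^{j(i)})_n$, so that the associated vectors $y_1,y_2,\ldots\in c_{00}$ have successive supports and
\[g_Ix\in O\quad\text{for all finite }I\subseteq\N,\qquad\text{where }g_I:=\sum_{i\in I}g_i.\]
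This is possible because at each step there are finitely many previous sums $g_I$, and $(g_I+a_n^j)x\to g_Ix\in O$ for each of them.

Put $u_i:=\widehat y_{2i-1}-\widehat y_{2i}$, so that $Qu_i=g_{2i-1}-g_{2i}$. By \eqref{E:dev}, each $u_i$ is $\delta$-tame for all $\delta$. Along the indices with $j(i)=j$ we have $m(u_i)\to2\eta_j$. So the set $\mcU$ of signed sums of the $u_i$ is $(3\eta_j/2)$-rich for all $j$, and hence it is a system. For $u\in\mcU$ we have $Qu=g_I-g_{I'}$ for some $I,I'$. Thus $Qu$ maps the point $g_{I'}x$ of $O$ into $O$.

Fix $k$ and $r_0>0$, and apply Proposition \ref{P:drift} with $\delta\to0$ and with $O$ shrinking to $x$. We obtain $x_n\to x$, $b_n\in A$ and $r_n\in[r_0,6r_0]$ with $b_nx_n\to x$ and $b_n-r_nQ\iota e_k\to0$. If $r$ is a limit point of $(r_n)$, then $rQ\iota e_k$ fixes $x$. As $r_0$ is arbitrary, the closed subgroup $\Stab(x)$ contains the whole line through $Q\iota e_k$. These lines generate a dense subgroup of $A$.
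\end{proof}

\subsection{Essential countability}
We use the following lemma of Kechris; see \cite[Lemma 7.6.1]{Kan} or \cite{Hj05}.

\begin{lemma}\label{L:Kechris}
Let $E$ be a Borel equivalence relation on a Polish space $X$, and let $\Phi$ be a Borel map from $X$ to a standard Borel space. If the $\Phi$-images of the $E$-classes are countable and pairwise disjoint, then $E$ is essentially countable.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:counter}]
For (1), let $A'\le A$ be closed and not locally compact. The base point of the Polish $A$-space $A/A'$ lies in no $X_s$, so $A'=A$ by Proposition \ref{P:recurrence}.

For (3), let $G=\Z\ltimes A$. By Lemma \ref{L:infinite} there is a ball $V$ such that finitely many translates of $V$ do not cover $B(1)$. Every $W\subseteq_1G$ has a conjugate containing $B(1)$. So $\rk^*(V,G)\ge2$ and $\rk^*(G)\ge3$.

For (2), let $G$ be $A$ or $\Z\ltimes A$. By \cite[Theorem 5.2.1]{BK} it is enough to consider a Polish $G$-space $X$. Fix a compatible metric $d$ and a countable basis for $X$, and a countable dense set $D\subseteq A$. Each $X_s$ is $A$-invariant, since $A$ is abelian. It is also Borel. Indeed, $x\in X_s$ if and only if for every rational $\eta>0$ there are a rational $\delta>0$ and a finite $F\subseteq D$, so that each $a\in D\cap B(s)$ with $d(ax,x)<\delta$ is within $\eta$ of $F$. By Proposition \ref{P:recurrence}, we can therefore partition $X$ into $A$-invariant Borel sets $X^0,X^1,\dots$, where $X^0$ is fixed pointwise by $A$ and $X^j\subseteq X_{6/j}$ for $j\ge1$.

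Let $j\ge1$, $r:=1/j$ and $x\in X^j$. Suppose that $a_n,a\in B(3r)$ and $a_nx\to ax$. Then every subsequence of $(a_n-a)$ has a subsequence converging to an element of $\Stab(x)$. So the orbit map is a homeomorphism from the image of $B(3r)$ in $A/\Stab(x)$, which is open, onto $B(3r)x$. Consequently $B(2r)x$ is a $G_\delta$ subset of $X$, and $B(r)x$ is relatively open in $B(3r)x$.

For basic open $O$ write $C_s(x,O):=\overline{B(s)x\cap O}$. This is a Borel function of $x$ with values in the Effros Borel space. By the previous paragraph there is a first basic open set $O(x)\ni x$ with $C_{3r}(x,O(x))=C_r(x,O(x))$, and $x\mapsto O(x)$ is Borel. For $x,y\in X^j$ we have
\begin{equation}\label{E:plaques}
x\in B(r)y\ \implies\ C_{2r}(x,O(y))=C_{2r}(y,O(y))\ \implies\ x\in Ay.
\end{equation}
The first implication holds because $B(r)y\subseteq B(2r)x\subseteq B(3r)y$. The second holds because two dense $G_\delta$ subsets of a nonempty closed set intersect.

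By \eqref{E:plaques}, $x\in Ay$ if and only if $C_{2r}(ax,O(y))=C_{2r}(y,O(y))$ for some $a\in D$. So $E^A_X$ is Borel. Since $A$ has countable index in $G$, so is $E^G_X$. Define $\Phi(x):=(0,x)$ on $X^0$, and
\[\Phi(x):=\big(j,\,O(x),\,C_{2/j}(x,O(x))\big)\quad\text{on }X^j\text{ for }j\ge1.\]
By \eqref{E:plaques}, $\Phi(x)=\Phi(y)$ implies $x\in Ay$. The $A$-orbit of $x\in X^j$ is covered by the sets $(a+B(r/2))x$ with $a\in D$. On each of these sets $\Phi(y)$ is determined by $O(y)$, again by \eqref{E:plaques}. So $\Phi$ takes countably many values on each $A$-orbit, and hence on each $G$-orbit. By Lemma \ref{L:Kechris}, $E^G_X$ is essentially countable.
\end{proof}

\begin{thebibliography}{KMPZ22}

\bibitem[All23]{All} S. Allison, \emph{Classification strength of Polish groups: involving $S_\infty$}, arXiv:2304.00139.

\bibitem[AP21]{AP21} S. Allison and A. Panagiotopoulos, \emph{Dynamical obstructions to classification by (co)homology and other TSI-group invariants}, Trans. Amer. Math. Soc. 374 (2021).

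\bibitem[AP24]{AP} S. Allison and A. Panagiotopoulos, \emph{The class and dynamics of $\alpha$-balanced Polish groups}, arXiv:2406.06082.

\bibitem[AD97]{AD} S. A. Argyros and I. Deliyanni, \emph{Examples of asymptotic $\ell_1$ Banach spaces}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem[BK96]{BK} H. Becker and A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, Cambridge Univ. Press, 1996.

\bibitem[DW26]{DW} L. Ding and X. Wang, \emph{On the complexity of extensions of non-archimedean Polish groups admitting a compatible complete left-invariant metric}, arXiv:2605.24379.

\bibitem[FR85]{FR} J. Feldman and A. Ramsay, \emph{Countable sections for free actions of groups}, Adv. Math. 55 (1985).

\bibitem[GM93]{GM} W. T. Gowers and B. Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993).

\bibitem[Hjo00]{Hj00} G. Hjorth, \emph{Classification and orbit equivalence relations}, Amer. Math. Soc., 2000.

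\bibitem[Hjo05]{Hj05} G. Hjorth, \emph{A dichotomy theorem for being essentially countable}, Contemp. Math. 380 (2005).

\bibitem[Kal95]{Kal} N. J. Kalton, \emph{The basic sequence problem}, Studia Math. 116 (1995).

\bibitem[KPR84]{KPR} N. J. Kalton, N. T. Peck and J. W. Roberts, \emph{An $F$-space sampler}, Cambridge Univ. Press, 1984.

\bibitem[Kan08]{Kan} V. Kanovei, \emph{Borel equivalence relations: structure and classification}, Amer. Math. Soc., 2008.

\bibitem[Kec92]{Kec92} A. S. Kechris, \emph{Countable sections for locally compact group actions}, Ergodic Theory Dynam. Systems 12 (1992).

\bibitem[Kec95]{Kec95} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem[KMPZ22]{KMPZ} A. S. Kechris, M. Malicki, A. Panagiotopoulos and J. Zielinski, \emph{On Polish groups admitting non-essentially countable actions}, Ergodic Theory Dynam. Systems 42 (2022).

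\bibitem[LP18]{LP} M. Lupini and A. Panagiotopoulos, \emph{Games orbits play and obstructions to Borel reducibility}, Groups Geom. Dyn. 12 (2018).

\bibitem[MR77]{MR} B. Maurey and H. P. Rosenthal, \emph{Normalized weakly null sequence with no unconditional subsequence}, Studia Math. 61 (1977).

\bibitem[OS94]{OS} E. Odell and Th. Schlumprecht, \emph{The distortion problem}, Acta Math. 173 (1994).

\bibitem[Sch91]{Sch} Th. Schlumprecht, \emph{An arbitrarily distortable Banach space}, Israel J. Math. 76 (1991).

\bibitem[Sol00]{Sol} S. Solecki, \emph{Actions of non-compact and non-locally compact Polish groups}, J. Symbolic Logic 65 (2000).

\bibitem[Tho06]{Tho} A. Thompson, \emph{A metamathematical condition equivalent to the existence of a complete left invariant metric for a Polish group}, J. Symbolic Logic 71 (2006).

\end{thebibliography}

\end{document}
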